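# A positive basis for the spherical double affine Hecke algebra

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The spherical double affine Hecke algebra of $GL_N$ is generated by two commutative algebras, the symmetric Laurent polynomials and the Macdonald operators, and it carries an action of $SL_2(\mathbb Z)$. For every $N$ we construct a basis which is permuted by this group, contains the monomial symmetric functions of both algebras, and has positive structure constants.

In rank one the algebra is essentially the skein algebra of a punctured torus. There the positivity was conjectured by Thurston [T] and proved by Bousseau [B], the case $t=q$ being due to Frohman and Gelca [FG]. In higher rank an invariant positive basis is expected from the duality of line operators [GMN]. Cautis and Williams [CW] give positive bases for $K$-theoretic Coulomb branches, a class which includes our algebra. Their construction singles out one of the two subalgebras, and as far as we know its invariance has not been established.

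Let $\mathbb F=\mathbb Q(v,\mu)$, $q=v^2$ and $t=-v\mu$. The basis is indexed by multisets of $N$ vectors in $\mathbb Z^2$. A typical product, for $N=2$, is
$$\vartheta_{\{(1,1),0\}}\vartheta_{\{(1,-1),0\}}=v^{-2}\vartheta_{\{(2,0),0\}}+\vartheta_{\{(1,1),(1,-1)\}}+v^{-1}(v+v^{-1}+\mu+\mu^{-1})\vartheta_{\{(1,0),(1,0)\}}.$$

Write $T_i$ for the shift $x_i\mapsto qx_i$. The Macdonald operators [M] are
$$\mathcal M_r=t^{r(r-1)/2}\sum_{|S|=r}\ \prod_{i\in S,\,j\notin S}\frac{tx_i-x_j}{x_i-x_j}\ \prod_{i\in S}T_i ,\qquad 1\le r\le N.$$
Let $g\mapsto g(Y)$ be the homomorphism on symmetric Laurent polynomials which sends the $r$-th elementary polynomial to $\mathcal M_r$. The operators $g(x)$ and $g(Y)$ generate an $\mathbb F$-algebra $\mathcal H$. This is the spherical double affine Hecke algebra in its polynomial representation ([C], [SV]).

Put $M=(\mathbb Z^2)^N$, with the actions of $W=S_N$ and $SL_2(\mathbb Z)$. We also write elements of $M$ as pairs $(\eta,\beta)$, where $\eta,\beta\in\mathbb Z^N$ list the first and second coordinates. For $\lambda\in\mathbb Z^N$, let $\mathbf m_\lambda$ be the monomial symmetric Laurent polynomial.

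**1.1. Theorem.** *The algebra $\mathcal H$ has a basis $\{\vartheta_p\mid p\in M/W\}$ such that:*

1. *$SL_2(\mathbb Z)$ acts by algebra automorphisms through $\vartheta_p\mapsto\vartheta_{gp}$;*
2. *$\vartheta_{(0,\lambda)}=\mathbf m_\lambda(x)$ and $\vartheta_{(\lambda,0)}=\mathbf m_\lambda(Y)$;*
3. *the structure constants belong to $\mathbb N[v^{\pm1},\mu^{\pm1}]$.*

Up to normalization, the action in (1) is Cherednik's: a rotation exchanges the two subalgebras, and a shear is conjugation by the Gaussian.

Part (3) gives positivity when $t$ is negative. The same basis is also positive in a range where $t$ is positive.

**1.2. Theorem.** *The structure constants are non-negative for $v>0$ and $q\le t\le1$.*

The last coefficient in the example equals $q^{-1}(1-t)(1-q/t)$. So for $q<1$, no other positive value of $t$ has this property.

The operators themselves are positive too. Let
$$\Gamma=\prod_{i<j}\frac{(qt^{-1}x_j/x_i;q)_\infty}{(qx_j/x_i;q)_\infty}.$$
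For $A\in\mathcal H$, define $\widetilde A$ by expanding $\Gamma A\Gamma^{-1}$ in powers of the $x_{i+1}/x_i$ and replacing $T_i$ by $t^{i-N}T_i$.

**1.3. Theorem.** *The coefficient of each $x^\beta T^\eta$ in $\widetilde\vartheta_p$ belongs to $\mathbb N[v^{\pm1},\mu^{\pm1}]$, and is non-negative for $v>0$ and $q\le t\le1$.*

The argument draws on three bodies of earlier work.

The first is the construction of theta functions from systems of walls, developed in [KS1], [KS2], [CPS], [GHK] and [GHKK]. Monomial symmetric functions in a different algebra were identified with theta functions in [OA].

The second is the positivity of scattering in the plane, from [GPS], [FS] and [DM].

The third is Bousseau's theorem in rank one. We place a copy of his walls around each diagonal in the space of $N$ points of the plane, and let the copies scatter. Our main task is to prove that the result is consistent, even though the new walls run into the diagonals.

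The walls can be defined for any root system, but we identify the algebra only for $GL_N$ and make no claim about the other types.

## 2. Preliminaries

In this section we fix conventions and state the results that we borrow.

Let $\omega(m,m')=\sum_i\det(m_i,m_i')$. The quantum torus has basis $z^m$, $m\in M$, with $z^mz^{m'}=v^{\omega(m,m')}z^{m+m'}$. We identify $z^{(\eta,\beta)}$ with $v^{\eta\cdot\beta}x^\beta T^\eta$. With $[a]=(v^a-v^{-a})/(v-v^{-1})$, the derivations $\partial_nz^m=[\omega(n,m)]z^{n+m}$ satisfy
$$[\partial_n,\partial_m]=[\omega(n,m)]\,\partial_{n+m}.$$
These formulas make sense for any lattice with a skew form.

**Definition:** A *wall* with exponent $n$ and coefficient $c$ is a piece of a hyperplane $\omega(n,\cdot)=\text{const}$. Crossing it in the direction in which $\omega(n,\cdot)$ decreases acts by $\exp(c\,\partial_n)$, and the opposite crossing acts by the inverse. A system of walls is *consistent* along a loop if the product of the crossings is $1$.

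Thus a path with velocity $-m$, crossing parallel walls with coefficients $c_n$, sends
$$z^m\longmapsto z^m\cdot\exp\Big(\sum_n c_n\,[\,|\omega(n,m)|\,]\,z^n\Big),\tag{$*$}$$
where on the right the monomials are multiplied by simply adding exponents.

For $j,l\in\mathbb Z$ put
$$L_{n,j,l}=\sum_{r\ge1}\frac{(-1)^{(j+1)(r-1)}v^{jr}\mu^{lr}}{r\,[r]}\,\partial_{rn}.$$
We call $\sum c_n\partial_n$ *effective* if it is a sum of such series, with finitely many for each $n$. The exponential in $(*)$ attached to $L_{n,j,l}$ is a product of factors $1+v^a\mu^lz^n$ for $j$ even, and $(1-v^a\mu^lz^n)^{-1}$ for $j$ odd.

Let $\Pi$ be a lattice with a skew form of rank two. In the plane $\Pi_{\mathbb R}/\mathrm{rad}$, for $m\notin\mathrm{rad}$, put walls with exponent $m$ on the rays $\mathbb R_+m$ and $-\mathbb R_+m$. Call their coefficients the *input* $A_m$ and the *output* $B_m$.

**2.1. Proposition.**

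1. *There are unique power series $B_m$ in the inputs for which a loop around the origin is consistent. Each monomial $A_{m_1}\cdots A_{m_k}$ of $B_m-A_m$ has $\sum m_a=m$, and $\omega(m_a,m_b)\ne0$ for some $a,b$.*
2. *If the form is integral, the coefficients of $B_m-A_m$ belong to $\mathbb Q_{\ge0}[v^{\pm1}]$.*
3. *If moreover $\sum A_m\partial_m$ is effective and supported in a strictly convex cone, then $\sum(B_m-A_m)\partial_m$ is effective.* ∎

Part (1) is the lemma of Kontsevich and Soibelman [KS1]. Part (2) is the tropical formula of [GPS] and [FS], in which each trivalent vertex contributes $[\,|\omega|\,]$. Part (3) is the preservation of positivity of Davison and Mandel [DM], with $\mu$ treated as a central monomial.

Part (1) also applies to a planar system which is consistent around each point of a disc, provided that its walls meet the boundary circle in the cyclic order of their directions. Indeed, the boundary is then a consistent loop, and parallel walls commute.

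Next consider $\mathbb Z^2$ with the form $\frac12\det$. Define $f$ and $\kappa_r$ by
$$f(s)=\frac{(1+\mu s)(1+\mu^{-1}s)}{(1-vs)(1-v^{-1}s)}=\exp\sum_{r\ge1}[r]\,\kappa_r\,s^r .$$
For each primitive $d\in\mathbb Z^2$ and each $r\ge1$, put a wall with exponent $-2rd$ and coefficient $\kappa_r$ on $\mathbb R_+d$. We call these walls the *rays*.

A *broken line* is a path $\xi$ coming from infinity, which carries a monomial $z^u$ and moves with velocity $-u$. On crossing a ray it may replace its monomial by any term of $(*)$. Its weight is the product of the chosen coefficients. The number $\det(\xi,u)$ is constant along it.

For nonzero $u',u$, let $w^\pm(u',u)$ be the total weight of the finitely many broken lines with initial exponent $u'$ or $-u'$, final exponent $u$, and $\det(\xi,u)=\pm1$.

**2.2. Proposition.** *We have $w^+(u',u)=w^-(u',u)$.* ∎

This follows from the consistency of the diagram $\mathfrak D_{1,1}$ in [B], where $A^2=v$ and $z=v+v^{-1}+\mu+\mu^{-1}$. The two numbers are the coefficients of $z^u$ in a theta function on the two sides of $-\mathbb R_+u$, and crossing that ray does not change this coefficient.

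## 3. The walls

Let $E=M\otimes\mathbb R$, and let $U\subset E$ be the complement of the diagonals $Q_i=Q_j$. For $Q\in E$ put
$$M_Q=\{m\in M\mid\omega(m,Q)=0\},$$
and call the rank of $M_Q$ the *depth* of $Q$.

A *leaf* is a nonzero vector $u\otimes(e_i-e_j)\in M$ with $u\in\mathbb Z^2$. If $Q_i=Q_j$, then $M_Q$ contains all the leaves for the pair $i,j$. Hence $Q\in U$ whenever $M_Q$ is isotropic, and a point of depth at most three lies on at most one diagonal.

If $M_Q\subset m^\perp$, then $M_{Q+\tau m}\cap m^\perp=M_Q$. So along the line $Q+\tau m$ the depth exceeds that of $Q$ by at most one. We call the direction $+m$ *upstream*.

A function on a rational subspace is *polyhedral* if it is constant on the chambers of a finite arrangement of rational linear hyperplanes. We ignore its values on the hyperplanes, and use $\varepsilon$ for limits as $\varepsilon\to0^+$.

**Definition:** Attach an indeterminate $k_n$ to each leaf $n$. For $m\ne0$ and $Q\in m^\perp$ of depth one, $\Omega_m(Q)$ is the sum of the following increments, over the points $Q_0$ of depth two upstream of $Q$.

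1. If $Q_0\notin U$, then $m$ is a leaf, and the increment is $k_m$.
2. If $Q_0\in U$, the increment is $B_m-A_m$, for $\Pi=M_{Q_0}$ and $A_n=\Omega_n(Q_0+\varepsilon n)$.

We regard $\Omega_m$ as the coefficient of a wall with exponent $m$ on $m^\perp$.

For $p\in M$ and $Q$ of depth zero, put $\vartheta_p(Q)=\sum_m\vartheta_{p,m}(Q)z^m$. Here $\vartheta_{p,m}(Q)$ is $1$ for $m\in Wp$ and $0$ otherwise, plus the following increments at the points $Q_0$ of depth one upstream of $Q$.

3. The increment is the coefficient of $z^m$ in $(\theta-1)\vartheta_p(Q_0+\varepsilon m)$, where $\theta$ is the crossing at $Q_0$ with velocity $-m$.

For a finite multiset $I$ of leaves, write $k^I$ for the corresponding monomial.

**3.1. Lemma.** *These rules determine the coefficient of each $k^I$ in $\Omega_m$ and $\vartheta_{p,m}$, and it is polyhedral. The construction is equivariant for $W\times SL_2(\mathbb Z)$.*

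*Proof:* We use induction on $|I|$. The coefficient of $k^I$ in an increment (2) involves only proper submultisets of $I$. It is supported on finitely many rational hyperplanes of $m^\perp$, which are transverse to $m$, and it is polyhedral on each of them. Summing upstream therefore gives a polyhedral function. The same argument applies to (3), and the rules are equivariant. ∎

For a convex, positively homogeneous function $h$ on $E$, let $h'(Q;m)$ be its one-sided derivative in the direction $m$. This is subadditive in $m$. It is non-decreasing as $Q$ moves upstream, and tends to $h(m)$. For a seminorm $\nu$ on $\mathbb R^2$, put
$$\phi_\nu(Q)=\sum_{i<j}\nu(Q_i-Q_j),\qquad \nu(I)=\sum_{u\otimes(e_i-e_j)\in I}2\nu(u).$$

**3.2. Lemma.** *Let $h$ be $W$-invariant. If $k^I$ occurs in $\Omega_m(Q)$, then*
$$h'(Q;m)\le0,\qquad \phi_\nu'(Q;m)\le-\nu(I).$$
*If $k^I$ occurs in $\vartheta_{p,m}(Q)$, then*
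$$h'(Q;m)\le h(p),\qquad \phi_\nu'(Q;m)\le\phi_\nu(p)-\nu(I).$$

*Proof:* First let $I$ be a single leaf $m=u\otimes(e_i-e_j)$. Then $Q=Q_0-\tau m$ with $\tau>0$ and $Q_0$ on the diagonal. The function $\tau\mapsto h(Q_0-\tau m)$ is even and convex, which gives the first inequality. In $\phi_\nu$ the term for the pair $i,j$ is $2|\tau|\nu(u)$, and the sum of the other terms is even and convex. This gives the second.

In general, some increment at an upstream point $Q_0$ contains a product of inputs with exponents $m_a$ adding up to $m$. We have
$$h'(Q;m)\le h'(Q_0;m)\le\sum_a h'(Q_0;m_a)\le\sum_a h'(Q_0+\varepsilon m_a;m_a),$$
and we conclude by induction. For $\vartheta_p$ the induction starts from $h'(Q;wp)\le h(p)$. ∎

Let $\phi=\phi_\nu$ for the Euclidean norm, and define the *order* by $\operatorname{ord}_Q(m)=-\phi'(Q;m)$. On $U$ it is linear in $m$ and continuous in $Q$. It does not increase upstream, and it is at most $\phi(m)$.

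By the lemma, each $\Omega_m$ and $\vartheta_{p,m}$ involves only finitely many $I$. Moreover
$$\Omega_m(Q)\ne0\ \Rightarrow\ \operatorname{ord}_Q(m)\ge\max(2,|m|),\qquad \vartheta_{p,m}(Q)\ne0\ \Rightarrow\ \operatorname{ord}_Q(m)\ge|m|-C_p,\tag{$**$}$$
with $C_p=|p|+\phi(p)$. Thus only finitely many exponents occur below any given order.

From now on we set $k_n=\kappa_r$ when $n$ is $r$ times a primitive vector.

## 4. The diagonals

In this section we prove a nonlinear form of Proposition 2.2. We work in the plane with its rays.

Let $u_1,\dots,u_l$ be nonzero vectors in $\mathbb Z^2$, and let $y_1,\dots,y_l$ be commuting variables with $y_j^2=0$. For $c\in\mathbb R^l$ put $c_J=\sum_{j\in J}c_j$. We call $c$ *admissible* if $c_J\ne0$ for every nonempty $J\subset\{1,\dots,l\}$.

For admissible $c$, nonempty $J$ and $u\ne0$, put a wall with exponent $u$ on the line $\det(\xi,u)=c_J$. Its coefficient is $\prod_{j\in J}y_j$ times a step function. Far upstream, this function is $1$ if $(J,u)=(\{j\},\pm u_j)$ and $0$ otherwise. At each point it changes according to Proposition 2.1(1), the inputs being all the walls through that point, rays included.

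Give a ray with exponent $u$ the order $|u|$, and give the wall $(J,u)$ at $\xi$ the order
$$\sum_{j\in J}(|u_j|+2)-\langle\xi,u\rangle/|\xi| .$$
Orders add at a point and do not increase upstream. As in Lemma 3.2, the order of a nonzero contribution is at least $2|J|$ plus the total length of the ray exponents used. So each step function is a well-defined finite sum. Let $\Phi(J,u)$ be its value far downstream.

**4.1. Lemma.** *$\Phi(J,u)$ is the same for all admissible $c$.*

*Proof:* The possible breakpoints on each line depend linearly on $c$, so $\Phi(J,u)$ is constant on the cells of a finite hyperplane arrangement. The set of $c^0$ for which at most one $c^0_J$ vanishes is connected. It is therefore enough to compare two admissible families $c^0+\varepsilon c'$ and $c^0+\varepsilon c''$ at such a point. As $\varepsilon\to0$, each family gives step functions on the lines $\det(\xi,u)=c_J^0$. We claim that the two limits agree.

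Suppose not, and let $\rho$ be the infimum of the orders at which they differ. Choose a wall $(J,u)$ and a point of order $<\rho+1$ at which they differ. They agree far upstream. So there is a point $\xi_0$ upstream such that they agree just above it and differ just below it.

If $\xi_0\ne0$, apply Proposition 2.1(1) to a small disc around $\xi_0$. The output $(J,u)$ is determined by the input $(J,u)$ and by inputs of order $<\rho-1$. All of these agree, which is a contradiction.

If $\xi_0=0$, then $c_J^0=0$, and a small disc around $0$ meets only the rays and the lines with this $J$. Since $y_j^2=0$, the rule in this disc is linear in these lines, and is the rule $(*)$ for broken lines. The inputs $(J,u')$ and $(J,-u')$ are equal, by the symmetry $\xi\mapsto-\xi$. Their order is less than that of the output by $|u|+|u'|\ge2$, so they are the same for both families. The output is the sum, over pairs $\pm u'$, of this input times $w^\pm(u',u)$, the sign being that of $c_J$. By Proposition 2.2 the outputs agree, again a contradiction. ∎

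By polarization, the lemma also applies when the incoming pairs of lines have arbitrary coefficients, provided that all $c_j$ have the same sign. Each output is a polynomial in these coefficients, and it is unchanged when $c$ is replaced by $-c$.

## 5. Consistency

**5.1. Proposition.** *Let $Q$ have depth two, with $M_Q$ isotropic, and let $m\in M_Q$. Then $\Omega_m$ has the same limit at $Q$ from the two sides of $M_Q^\perp$ in $m^\perp$.*

*Proof:* Call $(Q,m)$ *bad* if the limits differ. Let $\rho$ be the infimum of the orders of bad pairs, and choose one of order $<\rho+1$. Far upstream both limits vanish, by $(**)$. Hence there is an upstream point $Q_0$ of depth three such that $(Q_0-\varepsilon m,m)$ is bad and $(Q_0+\varepsilon m,m)$ is not. The form has rank two on $M_{Q_0}$. Its radical is $\mathbb Zn$ for some $n$, and $m\notin\mathbb Zn$.

For $Q'$ near $Q_0$, each $\Omega_{m'}(Q')$ depends only on the restriction of $\omega(\cdot,Q')$ to $M_{Q_0}$, up to positive scaling. In this three-dimensional space consider the two slices $\omega(n,Q')=\pm1$. Each carries a planar system of walls obeying rule (2) away from the diagonals.

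The values of the wall $m'$ far upstream in the two slices are the two limits of $\Omega_{m'}$ at $Q_0+\varepsilon m'$. We call these the inputs. Similarly, the outputs are the two limits at $Q_0-\varepsilon m'$. We obtain a contradiction by showing that the outputs for $m$ agree.

Suppose first that $Q_0\in U$. By Proposition 2.1(1), applied to a large disc, the output for $m$ is determined by the input for $m$ and by inputs of order $<\rho-1$. These agree in the two slices.

Now suppose that $Q_0$ lies on the diagonal of $i,j$, and let $s$ be the transposition of $i$ and $j$. For $m'\in M_{Q_0}$ write
$$m'=\tfrac12\,u'\otimes(e_i-e_j)+a\,n,\qquad u'=m'_i-m'_j .$$
In the coordinate $\xi=Q'_i-Q'_j$, the wall $m'$ lies on the line $\det(\xi,u')=\pm2a$, and the form is $\frac12\det$.

The function $\phi-|\xi|$ is smooth near $Q_0$ and $s$-invariant. Let $-o$ be its differential at $Q_0$. Then $o(m')=a\cdot o(n)$. The order of the input for $m'$ is $o(m')-|u'|$, and that of the output is $o(m')+|u'|$.

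By $(**)$, every nonzero input has $o(m')>0$, so all of them have $a$ of the same sign. The walls with $a=0$ are exactly the rays of Section 2. The inputs for $m'$ and $sm'$ are equal. Thus the two slices are systems of the kind treated in Section 4, with opposite $c$.

Only inputs with $o(m')\le o(m)$ can contribute to the output for $m$. Their order is at most $o(m)-1<\rho-1$, so they agree in the two slices. By Lemma 4.1 the outputs agree. ∎

**5.2. Corollary.** *The walls are consistent around every point $Q\in U$ of depth two.*

*Proof:* If $M_Q$ is not isotropic, this is rule (2). Otherwise all the crossings commute, and each hyperplane is crossed twice, in opposite directions and with equal coefficients. ∎

**Definition:** A *section* is a family $F(Q)=\sum_m F_m(Q)z^m$ such that:

1. each $F_m$ is a polyhedral function on $E$;
2. for some constant $C$, $F_m(Q)\ne0$ implies $\operatorname{ord}_Q(m)\ge|m|-C$;
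3. at each point of depth one, the two limits of $F$ are related by the crossing.

For fixed $Q\in U$, the series obeying a bound as in (2) form an algebra, on which the crossings at $Q$ act.

**5.3. Proposition.** *Each $\vartheta_p$ is a section.*

*Proof:* Only (3) remains. Let $M_Q=\mathbb Zn$. If $\omega(n,m)\ne0$, the required relation for the coefficient of $z^m$ is rule (3). If $\omega(n,m)=0$, we must show that $\vartheta_{p,m}$ does not jump at $Q$. This is clear for $m=0$.

Call $(Q,m)$ bad if there is such a jump, and define $\rho$ as before; it is finite by $(**)$. Choose a bad pair of order $<\rho+1$. There is no jump far upstream. So there is an upstream point $Q_0$ of depth two with a jump at $Q_0-\varepsilon m$ and none at $Q_0+\varepsilon m$.

Suppose that $Q_0\in U$. Go once around $Q_0$, working modulo terms of order $\ge\rho+2$. At each of the finitely many half-hyperplanes that matter, condition (3) fails by an error of order $\ge\rho$. Crossings act trivially on such errors, so by Corollary 5.2 the errors add up to zero. But $z^m$ can occur only in the errors at $Q_0\pm\varepsilon m$, and it occurs in exactly one of them. This is a contradiction.

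Suppose that $Q_0$ lies on the diagonal of $i,j$. The only walls near $Q_0$ are the rays in the coordinate $\xi=Q'_i-Q'_j$, and rule (3) is the rule for broken lines. Put $u=m_i-m_j\ne0$. The inputs which contribute to $m$ are the numbers $\vartheta_{p,m'}(Q_0+\varepsilon m')$ with
$$m'-m\in\mathbb Z^2\otimes(e_i-e_j),\qquad u'=m_i'-m_j'\ne0.$$
Their order is less than that of the output by $|u|+|u'|\ge2$, so they have no jump. The inputs for $u'$ and $-u'$ are equal, by $W$-invariance. The two limits at $Q_0-\varepsilon m$ are therefore the same combination of the $w^+(u',u)$ and of the $w^-(u',u)$. They agree by Proposition 2.2, a contradiction. ∎

## 6. The algebra of theta functions

For a section $F$ put
$$c_m(F)=\lim_{\tau\to\infty}F_m(Q+\tau m).$$
This does not depend on $Q$, because $F_m$ does not jump across hyperplanes containing $m$. By construction, $c_m(\vartheta_p)$ is $1$ for $m\in Wp$ and $0$ otherwise.

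**6.1. Lemma.** *If all $c_m(F)$ vanish, then $F=0$.*

*Proof:* Otherwise choose $F_m(Q)\ne0$ with order within $1$ of the infimum. Moving upstream, $F_m$ must change at some wall. By $(**)$, this requires a nonzero coefficient whose order is smaller by at least $2$. ∎

Let $\|m\|$ be the sum of the absolute values of the $2N$ coordinates of $m$.

**6.2. Proposition.** *The $\vartheta_p$ are a basis of an algebra $\mathcal A$ of sections. The coefficient of $\vartheta_m$ in $\vartheta_p\vartheta_{p'}$ is*
$$\lim_{\tau\to\infty}\ \sum_{m'+m''=m}v^{\omega(m',m'')}\,\vartheta_{p,m'}(Q+\tau m)\,\vartheta_{p',m''}(Q+\tau m).$$
*It vanishes unless $\|m\|\le\|p\|+\|p'\|$, and it is invariant under $SL_2(\mathbb Z)$.*

*Proof:* Since $\operatorname{ord}_Q(m)\le\phi(m)$, the bound $(**)$ confines $m'$ to a finite set independent of $Q$. The crossings are algebra automorphisms. So the pointwise product $F=\vartheta_p\vartheta_{p'}$ is a $W$-equivariant section, and the displayed number is $c_m(F)$.

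Lemma 3.2 with $h=\|\cdot\|$ gives the vanishing. By Lemma 6.1, $F$ equals the finite sum $\sum_{m\in M/W}c_m(F)\vartheta_m$. Invariance follows from Lemma 3.1. ∎

At $t=q$ we have $f=1$. Then there are no walls, and $\vartheta_p=\sum_{m\in Wp}z^m$.

**6.3. Lemma.** *$\mathcal A$ is generated by the $\vartheta_{(0,\lambda)}$ and $\vartheta_{(\lambda,0)}$.*

*Proof:* Give $\vartheta_p$ the degree $\|p\|$. We claim that products of the generators of total degree $\le d$ span the finite-dimensional space of elements of degree $\le d$. The rank of a matrix can only drop under specialization, so it suffices to check this at $t=q$.

There the elements $P_u=\sum_iz^{u\otimes e_i}$ satisfy
$$[P_{(a,0)},P_{(0,b)}]=(v^{ab}-v^{-ab})P_{(a,b)}.$$
For nonzero $u_1,\dots,u_l$ with $l\le N$, the product $P_{u_1}\cdots P_{u_l}$ is a nonzero multiple of the orbit sum of $(u_1,\dots,u_l,0,\dots,0)$, plus orbit sums with fewer nonzero components and no larger degree. The claim follows by induction on $l$. ∎

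## 7. The Macdonald operators

Fix rationally independent numbers $b_1>\dots>b_N$, and let $Q_0=(0,b)\in U$. Then $M_{Q_0}$ consists of the *vertical* vectors $(0,\beta)$. For $a\in\mathbb R^N$ with rationally independent coordinates, define
$$\iota_a(F)=F\big((\varepsilon a,b)\big),$$
the limit being taken coefficientwise. This is an algebra homomorphism on $\mathcal A$.

**7.1. Lemma.** *$\iota_a$ is injective.*

*Proof:* Let $Q$ have depth zero, and apply Lemma 3.2 to $h=\max_w\langle wQ,\cdot\rangle$. It shows that every exponent $m$ of $\vartheta_p(Q)$ satisfies $\langle Q,m\rangle\le\max_w\langle Q,wp\rangle$. The exponent attaining this bound has a nonzero coefficient, since that coefficient is $1$ at $t=q$. Also, $\langle Q,\cdot\rangle$ is injective on $M$.

So a nonzero combination of the $\vartheta_p$ has, at every such $Q$, a nonzero coefficient with exponent in the finite union of the orbits $Wp$. This persists in the limit. ∎

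Let $\psi=\phi_\nu$, where $\nu$ is the absolute value of the first coordinate. For vertical $m$, Lemma 3.2 applied to $\psi$ shows that $\Omega_m$ involves only vertical leaves. These do not scatter, by Proposition 2.1(1).

Hence the only walls near $Q_0$ are the hyperplanes $a_i=a_j$, $i<j$, carrying the monomials $(x_j/x_i)^r$ with coefficients $\kappa_r$. Crossing them multiplies the coefficient of each $T^\eta$ by an invertible series. In particular, the set of $\eta$ which occur in $\iota_a(\vartheta_{(\lambda,\beta)})$ does not depend on $a$.

Now apply Lemma 3.2 to $h(\eta,\beta)=\max_w\langle wa,\eta\rangle$, for all $a$. It shows that these $\eta$ lie in the convex hull of $W\lambda$.

**7.2. Proposition.** *Let $a_1>\dots>a_N$, and put $\varpi_r=e_1+\dots+e_r$. Then*
$$\iota_a(\vartheta_{(0,\lambda)})=\mathbf m_\lambda(x),\qquad \iota_a(\vartheta_{(\varpi_r,0)})=\widetilde{\mathcal M}_r .$$

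*Proof:* For $\vartheta_{(0,\lambda)}$ only $\eta=0$ occurs. By the inequality for $\psi$ all the leaves are vertical, and so there are no increments. This gives the first formula.

For $p=(\varpi_r,0)$, each $\eta$ is the indicator vector of an $r$-element set $S$. Choose $a'$ whose $r$ largest coordinates are those in $S$. For $Q=(\varepsilon a',b)$ and $m=(\eta,\beta)$ we have
$$\psi'(Q;m)=r(N-r)=\psi(p),$$
so again all the leaves are vertical. Upstream of $Q$ no two first coordinates become equal, so there are no increments. Thus the coefficient of $T^\eta$ in $\iota_{a'}(\vartheta_p)$ is $1$.

We pass from $a'$ to $a$ using $(*)$. The crossings which affect $T^\eta$ are those with $i<j$, $i\notin S$, $j\in S$. This gives
$$\iota_a(\vartheta_p)=\sum_{|S|=r}\ \prod_{i<j,\ i\notin S,\ j\in S}f(vx_j/x_i)\ \prod_{j\in S}T_j .$$

To compute $\widetilde{\mathcal M}_r$, write $s=x_j/x_i$ for $i<j$. The coefficient of $T^\eta$ in $\mathcal M_r$ is $\prod_{i\in S}t^{N-i}$ times a product over the pairs separated by $S$. The factor is $(1-s/t)/(1-s)$ if $i\in S$, and $(1-ts)/(1-s)$ if $j\in S$. Conjugation by $\Gamma$ cancels the first, and turns the second into
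$$\frac{(1-ts)(1-qs/t)}{(1-s)(1-qs)}=f(vs).$$
Rescaling the $T_i$ removes the power of $t$. ∎

*Proof:* (of Theorem 1.1 (1) and (2)) By Lemma 7.1 and Proposition 7.2, the $\vartheta_{(0,\lambda)}$ multiply like the $\mathbf m_\lambda$. By Proposition 6.2, so do the $\vartheta_{(\lambda,0)}$. Hence $\iota_a(\vartheta_{(\lambda,0)})=\widetilde{\mathbf m_\lambda(Y)}$.

The map $A\mapsto\widetilde A$ is an injective homomorphism on $\mathcal H$, and by Lemma 6.3 its image is $\iota_a(\mathcal A)$. This identifies $\mathcal A$ with $\mathcal H$, and (1) follows from Proposition 6.2. ∎

The shear $(\eta,\beta)\mapsto(\eta,\beta+\eta)$ fixes $Q_0$ and the first coordinates. So it acts on $\mathcal H$ by $T_i\mapsto vx_iT_i$, which is conjugation by the Gaussian.

## 8. Positivity

**8.1. Proposition.** *For each $Q$ of depth one, $\sum_m\Omega_m(Q)\partial_m$ is effective.*

*Proof:* We show, by induction on the even integer $c$, that for all $Q$ this series agrees with an effective one in orders $<c$. For $c=2$ there is nothing to prove, by $(**)$.

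Assume the statement for $c$. The exponents occurring at $Q$ are positive multiples of a single vector. Those of order $<c+2$ receive increments at finitely many upstream points $Q_0$, where their order is still $<c+2$.

If $Q_0$ lies on a diagonal, the total increment is
$$L_{n,0,1}+L_{n,0,-1}+L_{n,1,0}+L_{n,-1,0}$$
for a primitive leaf $n$, by the formula for $f$.

If $Q_0\in U$, the increments of order $<c+2$ depend only on inputs of order $<c$. By induction we may replace the inputs by an effective series, supported in the cone $|m|\le\operatorname{ord}_{Q_0}(m)$. Proposition 2.1(3) then applies, and completes the induction.

Finally, the expansion in the $L_{n,j,l}$ is triangular in $n$, so its multiplicities do not depend on $c$. ∎

**8.2. Corollary.** *Each $\vartheta_{p,m}(Q)$ belongs to $\mathbb N[v^{\pm1},\mu^{\pm1}]$, and is non-negative for $v>0$ and $q\le t\le1$.*

*Proof:* By Proposition 8.1, the exponential in $(*)$ has coefficients in $\mathbb N[v^{\pm1},\mu^{\pm1}]$. The first assertion follows from rule (3), by induction on the order.

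For the second, return to the indeterminates $k_n$. By Proposition 2.1(2) and $(*)$, each $\vartheta_{p,m}(Q)$ is a polynomial in them with coefficients in $\mathbb Q_{\ge0}[v^{\pm1}]$. Their values
$$\kappa_r=\frac{(1-t^r)(1-q^rt^{-r})}{r\,[r]\,v^r}$$
are non-negative in the stated range. ∎

*Proof:* (of Theorems 1.1 (3), 1.2 and 1.3) The assertions about structure constants follow from Corollary 8.2 and Proposition 6.2. Theorem 1.3 follows from the corollary because $\widetilde\vartheta_p=\iota_a(\vartheta_p)$. ∎
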